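\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem*{thmq}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{df}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sg}{\Sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}

\title{On the Optimal Capacity Bound for Surfaces in Manifolds
with Nonnegative Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under a topological hypothesis, Bray and Miao bounded the capacity of the
boundary of an asymptotically flat $3$-manifold with nonnegative scalar
curvature by its area and the $L^2$ norm of its mean curvature. We prove
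the sharp bound with the $L^{4/3}$ norm, for arbitrary topology. The
exponent $4/3$ is optimal, and so is the constant through which the
topology enters. Equality characterizes the spatial Schwarzschild
manifolds. The same method removes the convexity assumption from
Szeg\H{o}'s capacity inequality in $\R^3$, and gives a sharp lower bound
for the total mass.
\end{abstract}

\section{Introduction}

Our starting point is the following estimate of Bray and Miao.

\begin{thmq}[\cite{BM}]
Let $(M^3,g)$ be asymptotically flat, with nonnegative scalar curvature
and connected boundary $\Sg$. If $M$ is diffeomorphic to the complement of
a bounded domain in $\R^3$, then the capacity of $\Sg$ satisfies
\begin{equation}\label{BM}
C(\Sg)\le \sqrt{\frac{|\Sg|}{16\pi}}
\left(1+\sqrt{\frac1{16\pi}\int_\Sg H^2}\right).
\end{equation}
The manifolds attaining equality are exactly the Schwarzschild exteriors
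\begin{equation}\label{Schw}
\left([r_0,\infty)\times S^2,\ \frac{dr^2}{1-2m/r}+r^2g_{S^2}\right),
\qquad r_0>0,\quad r_0\ge 2m .
\end{equation}
\end{thmq}

Here and below, $M$ is smooth, connected and complete, with one end and a
nonempty compact smooth boundary $\Sg$. The area of $\Sg$ is $|\Sg|$, the
mean curvature $H$ is taken with respect to the normal pointing into $M$,
and $H_+=\max(H,0)$. The capacity $C(\Sg)$ is the infimum of
$\frac1{4\pi}\int_M|\nabla v|^2$ over locally Lipschitz $v$ that vanish on
$\Sg$ and tend to $1$ at infinity. It is attained by a harmonic function
$u$, the capacitary potential.

Inequality \eqref{BM} has been revisited many times. Miao \cite{Miao1}
derived it from a sharp bound for $\int_\Sg|\nabla u|^2$ in terms of
$\int_\Sg H^2$. Oronzio \cite{Or} and Chen and Fu \cite{CF} gave
refinements under additional assumptions on $H$, and versions for
$p$-capacities appear in \cite{HMT,XYZ}. These works assume that $\Sg$ is
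connected and that $M$ has simple topology. Jauregui \cite{Ja} recently
pointed out that the topological restriction in \eqref{BM} is an obstacle
in the problem of maximizing capacity among extensions of given boundary
data. We ask how much integrability of $H$ a capacity bound needs, and
what happens for general topology. In the setting of \cite{BM}, our
results answer the first question as follows.

\begin{cor}\label{cor}
Let $p\ge1$. The inequality
\begin{equation}\label{Lp}
C(\Sg)\le\sqrt{\frac{|\Sg|}{16\pi}}
+\frac{|\Sg|^{1-1/p}}{16\pi}\left(\int_\Sg|H|^p\right)^{1/p}
\end{equation}
holds for all manifolds in the theorem above if and only if $p\ge\frac43$.
\end{cor}

The right side of \eqref{Lp} is nondecreasing in $p$, and $p=2$ is
\eqref{BM}. To treat general topology we need one definition.

\begin{df}
A closed, embedded, two-sided surface $S\subset M$ is {\bf independent} if
its components are linearly independent in $H_2(M;\Z_2)$. We let $k(M)$ be
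the maximum of $\frac12\chi(S)$ over all independent surfaces $S$.
\end{df}

If $M$ is orientable, $k(M)$ is the largest number of disjoint embedded
spheres that are linearly independent in $H_2(M;\Z_2)$. Intersecting with
rays from the components of $\Sg$ to infinity shows that $\Sg$ is
independent, and so is a large coordinate sphere. Hence
\[
\chi(\Sg)\le 2k(M),\qquad 1\le k(M)\le\dim H_2(M;\Z_2).
\]
We have $k(M)=1$ for the complement of a bounded domain in $\R^3$, where
$H_2(M;\Z_2)=\Z_2$. The same holds if $M$ is orientable, $\Sg$ is
connected and $H_2(M,\Sg)=0$. Here is our main theorem.

\begin{thm}\label{main}
Let $(M^3,g)$ be asymptotically flat with nonnegative scalar curvature and
with boundary $\Sg$, not necessarily connected. Then
\begin{equation}\label{mainineq}
C(\Sg)\le\sqrt{\frac{k(M)\,|\Sg|}{16\pi}}
+\frac{|\Sg|^{1/4}}{16\pi}\left(\int_\Sg H_+^{4/3}\right)^{3/4}.
\end{equation}
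Equality holds if and only if $(M,g)$ is one of the manifolds
\eqref{Schw}.
\end{thm}

When $k(M)=1$, H\"older's inequality shows that \eqref{mainineq} is
strictly stronger than \eqref{BM} unless $H$ is a nonnegative constant.
Neither the exponent nor the dependence on $k(M)$ can be improved.

\begin{thm}\label{sharp}
{\rm(i)} Let $1\le p<\frac43$. On the complement of a ball in $\R^3$ there
is a sequence of scalar-flat, asymptotically flat metrics with
\[
H>0,\qquad |\Sg|=1,\qquad \int_\Sg H^p\to0,\qquad C(\Sg)\to\infty .
\]

{\rm(ii)} Let $k\ge1$ be an integer, $A>0$ and $I\ge0$. Let $M$ be the
connected sum of the complement of a ball in $\R^3$ with $k-1$ copies of
$S^1\times S^2$, so that $k(M)=k$. There is a sequence of asymptotically
flat metrics of nonnegative scalar curvature on $M$ for which
$|\Sg|\to A$, $\int_\Sg H_+^{4/3}\to I$, and the ratio of the two sides of
\eqref{mainineq} tends to $1$. If $I=0$, then $\Sg$ can be taken minimal.
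\end{thm}

In particular, a single handle can make \eqref{BM} false, even when $\Sg$
is a minimal sphere. Corollary~\ref{cor} follows from
Theorem~\ref{main}, H\"older's inequality and Theorem~\ref{sharp}(i).

In Euclidean space our method reaches the exponent $1$.

\begin{thm}\label{szego}
Let $\Omega\subset\R^3$ be a bounded domain with smooth connected boundary
$\Sg$. Then
\begin{equation}\label{szegoineq}
\frac1{4\pi C(\Sg)}\ge\int_0^\infty
\frac{dt}{|\Sg|+t\int_\Sg H_++4\pi t^2}.
\end{equation}
\end{thm}

For convex $\Omega$ this is Szeg\H{o}'s inequality \cite{PS}, and round
balls give equality. With $r=\sqrt{|\Sg|/4\pi}$ and
$\xi=\frac1{8\pi r}\int_\Sg H_+$, it reads
$C(\Sg)\le r\sqrt{\xi^2-1}/\operatorname{arcosh}\xi$ when $\xi>1$. Without
convexity, Xiong \cite{Xi} (see also \cite{LLX}) proved the weaker bound
in which $\xi$ is replaced by $(\frac1{16\pi}\int_\Sg H^2)^{1/2}$. Freire
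and Schwartz \cite{FS} proved $C(\Sg)\le r\xi$ for mean-convex outer
minimizing surfaces. By the Cauchy--Schwarz inequality, \eqref{szegoineq}
implies
\[
C(\Sg)\le r\int_0^\infty\frac{1+2\xi t+t^2}{(1+t)^4}\,dt
=\frac{r(2+\xi)}3 .
\]
Together with the recent Minkowski inequality $\int_\Sg|H|\ge8\pi r$ of
\cite{LL}, this gives \eqref{Lp} in $\R^3$ for every $p\ge1$. The
threshold $\frac43$ is therefore an effect of the ambient curvature.

Our proof estimates the energy of functions with prescribed level
surfaces, as in \cite{PS,BM}. Bray and Miao take these surfaces from
inverse mean curvature flow. We use the speed $H^{-1/3}$, under which
$\int H^{4/3}$ grows at most linearly. Flows by such powers have been
studied for star-shaped Euclidean hypersurfaces \cite{Ge}, but here we
must expect singularities. We avoid them by an elliptic regularization,
modeled on those of Huisken and Ilmanen \cite{HI} and Schulze \cite{Sc}.
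The regularized equation is chosen so that its own level surfaces obey an
exact monotonicity formula, and we never need a limiting flow. Critical
levels are handled by combining the Bochner and Gauss--Bonnet formulas, as
in the work of Stern \cite{St}.

Section~\ref{levels} collects the variation formulas.
Theorems~\ref{main} and~\ref{szego} are proved in Section~\ref{capacity}.
Section~\ref{mass} applies the same estimates to the total mass, and
Section~\ref{examples} constructs the examples of Theorem~\ref{sharp}.

\section{Mean curvature integrals on moving surfaces}\label{levels}

For a surface with unit normal $\nu$, second fundamental form $\II$ and
Gauss curvature $K$, put
\[
\cK=H^2-|\II|^2-\Ric(\nu,\nu).
\]
The Gauss equation gives $\cK=K-\frac12R+\frac12(H^2-|\II|^2)$, where $R$
is the scalar curvature of $g$. Hence
\begin{equation}\label{gauss}
\cK\le K+\tfrac14H^2\quad\text{if }R\ge0,
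\qquad\qquad \cK=2K\quad\text{in }\R^3 .
\end{equation}

Let $(M,g)$ be as in Theorem~\ref{main}. Write
\[
k=k(M),\qquad A=|\Sg|,\qquad I=\int_\Sg H_+^{4/3},\qquad C=C(\Sg),
\qquad P=|\nabla u|\big|_\Sg .
\]
Then $P>0$ and $\int_\Sg P=4\pi C$. Move $\Sg$ into $M$ with smooth normal
speed $f>0$, and denote initial derivatives by dots. We use Hadamard's
formula for the capacity (see for instance the appendix of \cite{Ja}) and
$\dot H=-\Delta_\Sg f-(|\II|^2+\Ric(\nu,\nu))f$. With \eqref{gauss} they
give
\begin{equation}\label{var}
\dot A=\int_\Sg Hf,\qquad 4\pi\dot C=\int_\Sg P^2f,\qquad
\dot I\le\frac43\int_\Sg H_+^{1/3}(-\Delta_\Sg f+Kf).
\end{equation}
Suppose $H>0$ and take $f=H^{-1/3}$. Since
$\int_\Sg f^{-1}\Delta_\Sg f\ge0$, the Gauss--Bonnet theorem and
H\"older's inequality yield
\begin{equation}\label{flow}
\dot I\le\frac{16\pi k}3,\qquad
\dot A=\int_\Sg H^{2/3}\le\sqrt{AI},\qquad
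4\pi\dot C\ge\frac{(4\pi C)^2}{\int_\Sg H^{1/3}}
\ge\frac{(4\pi C)^2}{A^{3/4}I^{1/4}} .
\end{equation}
Inequality \eqref{mainineq} says that $4\pi C\le B(A,I)$, where
\[
B(A,I)=\sqrt{\pi kA}+\tfrac14A^{1/4}I^{3/4}.
\]
For $I>0$ this function satisfies
\begin{equation}\label{Bid}
\sqrt{AI}\,\frac{\partial B}{\partial A}
+\frac{16\pi k}3\,\frac{\partial B}{\partial I}
=\frac{\pi kA^{1/4}}{I^{1/4}}+\frac{\sqrt{\pi kI}}2
+\frac{I^{5/4}}{16A^{1/4}}
=\frac{B^2}{A^{3/4}I^{1/4}} .
\end{equation}
Thus $\frac1{4\pi C}-\frac1B$ is nonincreasing along a smooth flow with
speed $H^{-1/3}$. This would prove \eqref{mainineq} if such a flow always
existed and swept out $M$. As it need not, we turn to functions that may
have critical points.

For a smooth function $\phi$, let $\Sg_t=\{\phi=t\}$ and
$s=|\nabla\phi|$. On $\{s>0\}$ put
\[
\nu=\frac{\nabla\phi}s,\qquad H=\dv\nu,\qquad \sigma=\partial_\nu\log s,
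\qquad\text{so that}\quad\Delta\phi=s(H+\sigma).
\]
We write $\nabla^T$ for the gradient along the level surfaces. By Sard's
theorem almost every $t$ is a regular value.

\begin{lem}\label{level}
Let $D$ be a compact Riemannian $3$-manifold and $\phi:D\to[0,T]$ a smooth
function. Suppose that $\partial D=\Sg_0\cup\Sg_T$, that $s>0$ on
$\partial D$, and that $|\Delta\phi|\le cs$ for some constant $c$. At
regular values, $Y(t)=\int_{\Sg_t}Hs$ satisfies
\begin{equation}\label{Yprime}
Y'=\int_{\Sg_t}\left(\cK+H\sigma-|\nabla^T\log s|^2\right).
\end{equation}
This derivative is integrable, and $Y(t_2)-Y(t_1)\le\int_{t_1}^{t_2}Y'$
for regular values $t_1<t_2$. For $q\ge2$, the function $\int_{\Sg_t}s^q$
extends to an absolutely continuous function on $[0,T]$, with derivative
$\int_{\Sg_t}s^{q-1}(H+q\sigma)$.
\end{lem}

\begin{proof}
On $\{s>0\}$ let $X=\nabla s-(\Delta\phi)\nu$, so that
$\langle X,\nu\rangle=-Hs$. Bochner's formula and the identity
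$|\nabla^2\phi|^2-|\nabla s|^2=s^2|\II|^2+|\nabla^Ts|^2$ give
\[
\dv X=s\left(|\II|^2+|\nabla^T\log s|^2+\Ric(\nu,\nu)\right)-H\Delta\phi .
\]
Near a regular value $Y'=-\int_{\Sg_t}s^{-1}\dv X$, which is
\eqref{Yprime}. Also $\dv X$ is bounded below, because
$|H\Delta\phi|\le c|Hs|\le2c|\nabla^2\phi|$.

Let $\zeta$ be a smooth nondecreasing function equal to $0$ on $[0,\eta]$
and to $1$ on $[2\eta,\infty)$, with $\zeta'\le2/\eta$. Then
\[
\langle\nabla\zeta(s),X\rangle
=\zeta'(s)\left(|\nabla s|^2-\Delta\phi\,\partial_\nu s\right)
\ge-\tfrac14\zeta'(s)(\Delta\phi)^2\ge-2c^2\eta .
\]
Apply the divergence theorem to $\zeta(s)X$ on $\{t_1\le\phi\le t_2\}$ and
let $\eta\to0$. Fatou's lemma and the coarea formula give
\[
Y(t_1)-Y(t_2)\ge\int_{\{t_1<\phi<t_2,\ s>0\}}\dv X=-\int_{t_1}^{t_2}Y' .
\]
In particular $\dv X$ and $Y'$ are integrable. For the last assertion,
apply the divergence theorem and the coarea formula to the $C^1$ field
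$s^{q-1}\nabla\phi$. Its divergence is $s^q(H+q\sigma)$ where $s>0$, and
zero where $s=0$.
\end{proof}

\section{Capacity bounds in asymptotically flat manifolds}\label{capacity}

We use the same decay conditions as \cite{BM}.

\begin{df}
The manifold $(M^3,g)$ is {\bf asymptotically flat} if, outside a compact
set, it has coordinates $x$ ranging over the exterior of a ball in $\R^3$
in which $\partial^\alpha(g_{ij}-\delta_{ij})=O(|x|^{-1-|\alpha|})$ for
$|\alpha|\le2$.
\end{df}

Fix an even integer $q\ge4$ and let $p=q/(q-1)$. The flow with speed
$H^{1-p}$ has the level set equation $H=s^{q-1}$. For $0<\ep\le1$ we
replace it by
\begin{equation}\label{pde}
\Delta\phi-\frac{\nabla^2\phi(\nabla\phi,\nabla\phi)}{s^2+\ep^2}
=\left(1-\frac\theta q\right)s^q,
\qquad \theta=\frac{\ep^2}{s^2+\ep^2}\in(0,1].
\end{equation}
This equation is elliptic, and its coefficients are smooth in
$\nabla\phi$. Where $s>0$ it reads $H+\theta\sigma=(1-\theta/q)s^{q-1}$,
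or equivalently
\begin{equation}\label{key}
H+q\sigma=-\frac{q-\theta}\theta\,(H-s^{q-1}).
\end{equation}
The factor $1-\theta/q$ was inserted to obtain \eqref{key}.

\begin{prop}\label{exist}
Let $(M,g)$ be asymptotically flat and $T>0$. Let $D$ be the compact
region between $\Sg$ and a sufficiently large coordinate sphere $S_\rho$.
For each $\ep\in(0,1]$, equation \eqref{pde} has a smooth solution
$\phi=\phi_\ep$ on $D$ with $\phi=0$ on $\Sg$ and $\phi=T$ on $S_\rho$. It
has the following properties.
\begin{enumerate}
\item $|\nabla\phi|$ is bounded independently of $\ep$.
\item $\phi$ satisfies the hypotheses of Lemma~\ref{level}, and
$H\ge s^{q-1}$ on $S_\rho$.
\item Every regular level surface $\Sg_t$, $0<t<T$, is independent.
\end{enumerate}
\end{prop}

\begin{proof}
We first estimate any solution with boundary values $0$ on $\Sg$ and
$\tau\in[0,T]$ on $S_\rho$. We may regard \eqref{pde} as a homogeneous
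linear equation with bounded drift and no zeroth order term. Hence
$0\le\phi\le\tau$, and the strong maximum principle and Hopf's lemma
apply. Comparison with strict subsolutions and supersolutions is also
valid, since gradients agree at an interior extremum of the difference.

\emph{The outer boundary.} On $\{\rho/2\le|x|\le\rho\}$ consider
$\psi_-=\tau-2T(1-|x|/\rho)$. For large $\rho$, the quantities associated
with $\psi_-$ satisfy
\[
s\le\frac{4T}\rho,\qquad
H-|\sigma|=\frac2{|x|}+O(|x|^{-2})\ge\frac1\rho
>\left(\frac{4T}\rho\right)^{q-1}.
\]
Fix such a $\rho$. Then $\psi_-$ is a strict subsolution, so
$\psi_-\le\phi\le\tau$ on the annulus. On $S_\rho$ this gives
$|\nabla\phi|\le4T/\rho$ and $|\nabla\phi|^{q-1}\le H$.

\emph{The inner boundary.} There is a smooth function $\psi$ on $D$
without critical points that vanishes on $\Sg$ and is positive elsewhere.
To see this, take a Morse function on $M$ that is positive in the
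interior, equals the distance to $\Sg$ near $\Sg$, and equals $|x|$ near
infinity. Then move its finitely many critical points out of $D$ by a
compactly supported diffeomorphism of the interior of $M$. Multiplying
$\psi$ by a constant $L>0$ leaves $H$ and $\sigma$ unchanged and
multiplies $s$ by $L$. So for $L$ large, independently of $\ep$, the
function $L\psi$ is a strict supersolution and exceeds $T$ on $S_\rho$.
Thus $0\le\phi\le L\psi$, which bounds $|\nabla\phi|$ on $\Sg$.

\emph{The interior.} Write the left side of \eqref{pde} as
$a^{ij}\nabla_i\nabla_j\phi$. At a positive interior maximum of $s$ we
have $\nabla^2\phi(\nabla\phi,\cdot)=0$. Differentiating \eqref{pde} along
$\nabla\phi$ therefore gives
$a^{ij}\nabla^l\phi\,\nabla_l\nabla_i\nabla_j\phi=0$ at that point, while
\eqref{pde} itself gives $\Delta\phi\ge\frac34s^q$. Commuting derivatives,
we find
\[
0\ge\tfrac12a^{ij}\nabla_i\nabla_js^2
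=|\nabla^2\phi|^2+\Ric(\nabla\phi,\nabla\phi)
\ge\tfrac3{16}s^{2q}-s^2\max_D|\Ric| .
\]
So $s$ is bounded on $D$, independently of $\tau$ and $\ep$.

For fixed $\ep$ the equation is thus uniformly elliptic along solutions.
The global H\"older estimate for the gradient and the Schauder estimates
\cite[Chapters 13 and 6]{GT} bound all derivatives, uniformly in $\tau$.
The linearized operator has no zeroth order term, so its Dirichlet problem
is uniquely solvable. As $\phi=0$ is a solution for $\tau=0$, the
continuity method gives a solution for $\tau=T$.

This proves (1). The remaining parts of (2) follow from the strong maximum
principle, Hopf's lemma and \eqref{pde}; the constant $c$ in
Lemma~\ref{level} may depend on $\ep$. For (3), note that $M$ deformation
retracts to $D$. If $\Sg_t$ were not independent, some nonempty union of
its components would be the whole boundary of a compact region in the
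interior of $D$. By the maximum principle $\phi\equiv t$ on that region,
which is impossible for a regular value.
\end{proof}

The next proposition is the central estimate. We denote by $c_\ep(t)$ the
capacity of the set $\{\phi_\ep\le t\}$, defined using test functions that
vanish on this set. It is nondecreasing in $t$, and $c_\ep(0)=C(\Sg)$.

\begin{prop}\label{estimate}
Let $(M,g)$ be asymptotically flat. Suppose there is $\kappa>0$ such that
\begin{equation}\label{hyp}
\int_S\cK\le\kappa+\frac1q\int_SH^2
\qquad\text{for every independent surface }S.
\end{equation}
Let $\gamma=1-2/q$, and define
\[
\bar I(t)=\int_\Sg H_+^p+p\kappa t,\qquad
\bar A(t)=\left(|\Sg|^\gamma+\gamma\int_0^t\bar I^\gamma\right)^{1/\gamma},
\qquad \bar Q=\bar A^{1/p}\bar I^{1/q}.
\]
Fix $T$ and $D$ as in Proposition~\ref{exist}. There are functions
$e_\ep\ge0$, tending to $0$ in $L^1(0,T)$ as $\ep\to0$, such that
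\begin{equation}\label{Ebound}
E(t):=\int_{\Sg_t}s^q\le\bar I(t)+e_\ep(t)
\end{equation}
at regular values of $\phi_\ep$. Moreover,
\begin{equation}\label{cbound}
\limsup_{\ep\to0}4\pi c_\ep(t)\le\left(\int_t^T\frac1{\bar Q}\right)^{-1}
\qquad\text{for }0<t<T.
\end{equation}
Consequently,
\begin{equation}\label{Cbound}
\frac1{4\pi C(\Sg)}\ge\int_0^\infty\frac{dt}{\bar Q(t)} .
\end{equation}
\end{prop}

\begin{proof}
At regular values let
\[
J(t)=pY(t)-(p-1)E(t)=E(t)+p\int_{\Sg_t}s\,(H-s^{q-1}).
\]
Note that $p/q=p-1$ and $(p-1)(q-1)=1$. Young's inequality gives
$J(0)\le\int_\Sg H_+^p$, and Proposition~\ref{exist}(2) gives $J(T)\ge0$.
By Lemma~\ref{level}, \eqref{hyp} and \eqref{key},
\[
J'\le p\kappa+(p-1)\int_{\Sg_t}(H-s^{q-1})(H+q\sigma)
\le p\kappa-\int_{\Sg_t}\frac{(H-s^{q-1})^2}\theta .
\]
Lemma~\ref{level} allows us to integrate this across critical values.
Therefore
\[
J(t)\le\bar I(t),\qquad
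\int_0^T\!\!\int_{\Sg_t}\frac{(H-s^{q-1})^2}\theta\le\bar I(T).
\]
So \eqref{Ebound} holds with $e_\ep(t)=p\int_{\Sg_t}s|H-s^{q-1}|$. Since
$\theta s^2\le\ep^2$, the Cauchy--Schwarz inequality, the coarea formula
and the uniform gradient bound give
\[
\int_0^Te_\ep\le p\,\bar I(T)^{1/2}
\left(\int_0^T\!\!\int_{\Sg_t}\theta s^2\right)^{1/2}
\le p\,\ep\,\bar I(T)^{1/2}\left(\int_Ds\right)^{1/2}\longrightarrow0 .
\]

Next let $a=s/\sqrt{s^2+\ep^2}\le1$, and consider the regularized area
$\cA(t)=\int_{\Sg_t}a$. Equation \eqref{pde} can be written as
\[
\dv\frac{\nabla\phi}{\sqrt{s^2+\ep^2}}
=\left(1-\frac\theta q\right)a\,s^{q-1}.
\]
The right side vanishes at critical points, so $\cA$ extends to an
absolutely continuous function on $[0,T]$. We have $0<\cA(0)\le|\Sg|$, and
by H\"older's inequality
\[
0\le\cA'\le\int_{\Sg_t}a\,s^{q-2}\le\cA^{2/q}E^\gamma .
\]
Thus $(\cA^\gamma)'\le\gamma(\bar I^\gamma+e_\ep^\gamma)$, and
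$\cA\le\bar A+o(1)$ uniformly on $[0,T]$ as $\ep\to0$. Since
$s\le as+\ep a$,
\[
\int_{\Sg_t}s\le\cA^{1/p}E^{1/q}+\ep\cA\le\bar Q(t)+\tilde e_\ep(t),
\]
where $\tilde e_\ep\to0$ in $L^1(0,T)$.

Fix $t\in(0,T)$. Let $f$ be the Lipschitz function that vanishes on
$[0,t]$, has derivative proportional to $1/\bar Q$ on $[t,T]$, and has
$f(T)=1$. Extend $f\circ\phi$ by $1$ outside $D$. The coarea formula gives
\[
4\pi c_\ep(t)\le\int_D|\nabla(f\circ\phi)|^2
\le\int_t^T(f')^2(\bar Q+\tilde e_\ep)
\longrightarrow\left(\int_t^T\frac1{\bar Q}\right)^{-1}.
\]
This is \eqref{cbound}. Since $C(\Sg)\le c_\ep(t)$, letting $t\to0$ and
$T\to\infty$ gives \eqref{Cbound}.
\end{proof}

\begin{proof}[Proof of inequality \eqref{mainineq}]
By \eqref{gauss} and the Gauss--Bonnet theorem, \eqref{hyp} holds with
$q=4$ and $\kappa=4\pi k$. Then
\[
\bar I'=\frac{16\pi k}3,\qquad \bar A'=\sqrt{\bar A\bar I},\qquad
\bar Q=\bar A^{3/4}\bar I^{1/4}.
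\]
By \eqref{Bid}, the derivative of $-1/B(\bar A,\bar I)$ is $1/\bar Q$ for
$t>0$. Hence
\begin{equation}\label{tail}
\int_t^\infty\frac1{\bar Q}=\frac1{B(\bar A(t),\bar I(t))}
\qquad\text{for }t\ge0,
\end{equation}
and \eqref{Cbound} gives $4\pi C\le B(A,I)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{szego}]
In $M=\R^3\setminus\Omega$, every independent surface has
$\int_S\cK=4\pi\chi(S)\le8\pi$. So \eqref{hyp} holds with $\kappa=8\pi$
for every $q$. As $q\to\infty$, we have $p\to1$ and $\gamma\to1$, and for
each $t>0$,
\[
\bar I(t)\to\int_\Sg H_++8\pi t,\qquad
\bar Q(t)\to|\Sg|+t\int_\Sg H_++4\pi t^2 .
\]
Now apply Fatou's lemma to \eqref{Cbound}.
\end{proof}

It remains to study equality in Theorem~\ref{main}. We return to the
notation $k,A,I,C,P$ of Section~\ref{levels} and assume $R\ge0$. The first
lemma will let us start the smooth flow from an extremal surface.

\begin{lem}\label{positive}
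Suppose there are constants $c_1\ge0$ and $c_2>0$ such that
$4\pi\dot C\le c_1\dot A+c_2\dot I$ for every smooth speed $f>0$. Then
$H>0$ on $\Sg$.
\end{lem}

\begin{proof}
Let $\psi=H_+^{1/3}$. Then $H\le\psi^3$, the functions $\psi$ and $K$ are
bounded, and $\min P>0$. So by \eqref{var} there are constants $c,c'>0$
with
\[
\int_\Sg\psi\,(-\Delta_\Sg f+cf)\ge c'\int_\Sg f
\qquad\text{for all smooth }f>0 .
\]
Given a smooth $h>0$, take $f=(-\Delta_\Sg+c)^{-1}h>0$. This yields
$\int_\Sg\psi h\ge(c'/c)\int_\Sg h$. Hence $\psi\ge c'/c$.
\end{proof}

The second lemma adapts Miao's gradient estimate
\cite[Corollary 7.1]{Miao1} to general $k$ and to $H_+$. Its monotone
quantity is of the type used in \cite{AMO,Miao1,Or}.

\begin{lem}\label{harmonic}
If $\|P\|_{L^2(\Sg)}\ge\sqrt{\pi k}+\frac14\|H_+\|_{L^2(\Sg)}$, then
$(M,g)$ is one of the manifolds \eqref{Schw}.
\end{lem}

\begin{proof}
Write $\|H_+\|_{L^2}=4\sqrt{\pi k}\,\beta$ and
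$\|P\|_{L^2}=\sqrt{\pi k}\,\xi$, so that $\xi\ge1+\beta$. We apply
Lemma~\ref{level} to $\phi=u$ on the sets $\{u\le T\}$, $T<1$. Here
$\sigma=-H$, so $F(t)=\int_{\Sg_t}s^2$ satisfies $F'=-Y$. Put
\[
N=\beta+(1-\beta)t,\qquad z=(1-t)(1+N),\qquad \lambda=\frac{4N}z .
\]
Then $z'=-2N$ and $zN'=1-N^2$. As in Proposition~\ref{exist}, the regular
level surfaces are independent. So \eqref{Yprime} and \eqref{gauss} give
\[
Y'\le4\pi k-\tfrac32\lambda Y+\tfrac34\lambda^2F-\mathcal D,
\qquad
\mathcal D=\int_{\Sg_t}\left(\tfrac34(H-\lambda s)^2
+|\nabla^T\log s|^2\right).
\]
Define
\[
Z=Y-\frac{2+4N}z\,F+2\pi kz .
\]
Collecting the coefficients of $Y$, $F$ and $k$, we obtain
\[
Z'\le\frac{2(1-N)}z\,Z-\mathcal D=\frac{2N'}{1+N}\,Z-\mathcal D .
\]
The expansion $u=1-C|x|^{-1}+O(|x|^{-3/2})$ may be differentiated twice
\cite[Lemma A.2]{MMT}. It shows that $\Sg_t$ is a sphere for $t$ near $1$,
and that $Y=O(1-t)$ and $F=O((1-t)^2)$. Hence $Z\to0$ as $t\to1$. By
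Lemma~\ref{level}, the distributional derivative of $Z$ is at most $Z'$.
Therefore
\[
\frac{Z(0)}{(1+\beta)^2}\ge\int_0^1\frac{\mathcal D}{(1+N)^2}\,dt .
\]
On the other hand $Y(0)\le4\pi k\beta\xi$, so
\[
Z(0)\le2\pi k\,(1+\beta-\xi)\left(1+\frac{1+2\beta}{1+\beta}\,\xi\right)
\le0 .
\]
It follows that $\xi=1+\beta$ and that $\mathcal D=0$ almost everywhere.
By continuity, $H=\lambda(u)s$ and $\nabla^Ts=0$ on $\{s>0\}$.

Along an integral curve of $\nabla u/s^2$ we now have
$\frac d{dt}\log s=-\lambda(t)$. So the curves starting on $\Sg$ do not
approach a critical point at any $t<1$. They define a proper injective
local diffeomorphism $\Sg\times[0,1)\to M$, which is onto because $M$ is
connected. Thus $\Sg$ is a sphere, $M$ is the complement of a ball, and
$k=1$. Moreover $P$ is constant and $H=\lambda(0)P\ge0$. Hence
$4\pi C=\sqrt A\,\|P\|_{L^2}=\sqrt{\pi A}\,(1+\beta)$, which is equality
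in \eqref{BM}. The theorem of Bray and Miao completes the proof.
\end{proof}

\begin{proof}[Proof of the equality statement in Theorem~\ref{main}]
On the manifolds \eqref{Schw}, $H$ is a nonnegative constant and $k=1$. So
\eqref{mainineq} coincides with \eqref{BM} and is an equality.

Conversely, suppose $4\pi C=B(A,I)$. We claim that $H_+$ is constant. This
is clear if $I=0$. If $I>0$, apply \eqref{mainineq} to the exteriors of
nearby surfaces, which are diffeomorphic to $M$. We get
\[
4\pi\dot C\le\frac{\partial B}{\partial A}\dot A
+\frac{\partial B}{\partial I}\dot I
\qquad\text{for every }f>0 .
\]
By Lemma~\ref{positive}, $H>0$. Take $f=H^{-1/3}$. Comparison with
\eqref{Bid} shows that every inequality in \eqref{flow} is an equality. In
particular $\int_\Sg H^{2/3}=\sqrt{AI}$, so $H$ is constant. This proves
the claim. Consequently
\[
\sqrt A\,\|P\|_{L^2}\ge4\pi C=B(A,I)
=\sqrt A\left(\sqrt{\pi k}+\tfrac14\|H_+\|_{L^2}\right),
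\]
and Lemma~\ref{harmonic} applies.
\end{proof}

\section{A lower bound for the total mass}\label{mass}

In this section $M$ is diffeomorphic to the complement of a bounded domain
in $\R^3$, the boundary $\Sg$ is connected, and $R$ is nonnegative and
integrable. Let $m$ be the total (ADM) mass. Bray \cite{Br} proved
$m\ge C$ when $H=0$. The extension
$m\ge\big(1-(\frac1{16\pi}\int_\Sg H^2)^{1/2}\big)C$ was proved in
\cite{BM} for $\int_\Sg H^2\le16\pi$, and in \cite{Miao1} in general. We
prove a companion inequality that uses only the $L^{4/3}$ norm of $H_+$.
We do not claim that it implies the $L^2$ inequality.

\begin{thm}\label{massthm}
Under these assumptions, let
$\ell=\big(\frac1{16\pi}\int_\Sg H_+^{4/3}\big)^{3/2}$. Then
\begin{equation}\label{massineq}
m\ge C-\frac\ell2-\sqrt{\ell C+\frac{\ell^2}4}\,.
\end{equation}
Equality holds if and only if $(M,g)$ is one of the manifolds
\eqref{Schw}.
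\end{thm}

We need one result of Miao. For its validity under the present topological
assumption, see the remark following \cite[Theorem 1.5]{Miao2}.

\begin{thmq}[{\cite[Theorem 7.3]{Miao1}}]
Under the assumptions of this section,
\begin{equation}\label{miao}
2C-m\le2C\left(\frac1{4\pi}\int_\Sg P^2\right)^{1/2}.
\end{equation}
Equality holds only for the exterior of a rotationally symmetric sphere in
a spatial Schwarzschild manifold.
\end{thmq}

Let $w$ be the harmonic function with $w=P^{1/3}$ on $\Sg$ and
$w=1+b|x|^{-1}+o(|x|^{-1})$ at infinity. The metric $w^4g$ has nonnegative
scalar curvature, mass $m+2b$ and capacitary potential $u/w$. Its capacity
is $C+b=\frac1{4\pi}\int_\Sg Pw$, and the integral in \eqref{miao} becomes
$\int_\Sg P^2w^{-2}$. Applying \eqref{miao} to $w^4g$ therefore gives
\begin{equation}\label{zas}
2C-m\le2\left(\frac1{4\pi}\int_\Sg P^{4/3}\right)^{3/2}.
\end{equation}
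This is the known mass inequality for the zero area singularity of $u^4g$;
see Bray and Jauregui \cite{BJ} and Robbins \cite{Ro}.

\begin{proof}[Proof of Theorem~\ref{massthm}]
To prove \eqref{massineq} we may assume $m<C$. For $c\ge C$ put
\[
\Phi(c)=\frac{c-m}{\sqrt{2c-m}},\qquad\text{so that}\quad
\Phi'(c)=\frac c{(2c-m)^{3/2}}>0 .
\]
Then \eqref{massineq} is equivalent to $\Phi(C)\le\sqrt\ell$. If $\Sg$
moves with speed $f>0$, H\"older's inequality gives
\begin{equation}\label{holder}
\int_\Sg P^{4/3}\le\left(\int_\Sg P^2f\right)^{4/9}
\left(\int_\Sg P\right)^{4/9}\left(\int_\Sg f^{-4}\right)^{1/9}.
\end{equation}
Combining this with \eqref{var} and \eqref{zas}, we obtain
\begin{equation}\label{Phidot}
\Phi'(C)\,\dot C\ge\frac14
\left(\frac1{16\pi}\int_\Sg f^{-4}\right)^{-1/4}.
\end{equation}

Now use Proposition~\ref{estimate} with $q=4$ and $\kappa=4\pi$. A regular
level surface of $\phi_\ep$ is independent, hence connected, because
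$H_2(M;\Z_2)=\Z_2$. Its exterior therefore satisfies the assumptions of
this section, and \eqref{Phidot} applies to it with $f=1/s$. Since
$\Phi\circ c_\ep$ is nondecreasing, \eqref{Ebound} gives
\[
\Phi(c_\ep(t))-\Phi(C)\ge\frac14\int_0^t
\left(\frac{\bar I+e_\ep}{16\pi}\right)^{-1/4}.
\]
Let $\bar\ell=(\bar I/16\pi)^{3/2}$ and
$\bar C=B(\bar A,\bar I)/4\pi$. Send $\ep\to0$ along a sequence for which
$e_\ep\to0$ almost everywhere, and then send $T\to\infty$. By Fatou's
lemma, \eqref{cbound} and \eqref{tail},
\[
\Phi(\bar C(t))-\Phi(C)\ge\sqrt{\bar\ell(t)}-\sqrt\ell
\qquad\text{for all }t>0 .
\]
The functions $\bar a=(\bar A/16\pi)^{1/2}$ and $\bar\ell$ have the same
derivative. Hence $\bar C=\bar a+(\bar a\bar\ell)^{1/2}=2\bar\ell+O(1)$,
and $\Phi(\bar C)-\bar\ell^{1/2}\to0$ as $t\to\infty$. This proves
$\Phi(C)\le\sqrt\ell$.

On the manifolds \eqref{Schw}, let $N=\sqrt{1-2m/r_0}$. Then
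$C=\frac{r_0}2(1+N)$, $\ell=\frac{r_0}2N^2$ and $m=\frac{r_0}2(1-N^2)$, so
equality holds.

Conversely, suppose that equality holds. If $\ell=0$, then $m=C$, so
\eqref{miao} gives $\|P\|_{L^2}\ge\sqrt\pi$ and Lemma~\ref{harmonic}
applies. If $\ell>0$, then $m<C$ and $\Phi(C)=(I/16\pi)^{3/4}$. Applying
\eqref{massineq} to nearby surfaces gives
\[
\Phi'(C)\,\dot C\le\frac34\left(\frac I{16\pi}\right)^{-1/4}
\frac{\dot I}{16\pi}\qquad\text{for every }f>0 .
\]
By Lemma~\ref{positive}, $H>0$. For $f=H^{-1/3}$ we have
$\dot I\le16\pi/3$, so equality holds in \eqref{Phidot}, and hence in
\eqref{holder} and \eqref{zas}. Equality in \eqref{holder} makes $P^2f$,
$P$ and $f^{-4}$ proportional, so $P$ is constant. For constant $P$,
\eqref{zas} and \eqref{miao} coincide. By Miao's theorem and $H>0$, the
manifold is one of \eqref{Schw}.
\end{proof}

\section{Optimality of the estimate}\label{examples}

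Both parts of Theorem~\ref{sharp} come from one conformally flat
construction. Let $\mathbb H=\{(y,x_3):y\in\R^2,\ x_3\ge0\}$. Choose
interior points $o_1,\dots,o_k$ with mirror images $\bar o_j$, and
constants $a_j>0$. Put
\[
G=\sum_ja_j\left(\frac1{|x-o_j|}-\frac1{|x-\bar o_j|}\right).
\]
Let $V$ be a positive linear combination of the functions
$|x-\bar o_j|^{-1}$, plus the Poisson extension of a nonnegative function
in $C_c^\infty(\R^2)$. Let $w=G+V$.

Inversion about $\bar o_1$ maps $\mathbb H\cup\{\infty\}$ to a closed
ball, on which the Kelvin transform of $w$ is smooth and positive away
from the poles. So $g=w^4\delta$ is a scalar-flat metric on
$(\mathbb H\cup\{\infty\})\setminus\{o_1,\dots,o_k\}$. Its boundary $\Sg$
is a sphere, and it has an asymptotically flat end at each $o_j$. The
function $G/w$ is $g$-harmonic, vanishes on $\Sg$, and tends to $1$ at
every end. Writing $4\pi C$ for its flux through $\Sg$, we have
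\begin{equation}\label{conf}
4\pi C=\int_{\R^2}V\,\partial_3G\,dy,\qquad
|\Sg|=\int_{\R^2}V^4\,dy,\qquad H=\frac{4\,\partial_3w}{V^3}.
\end{equation}
In particular, when $H\ge0$,
\begin{equation}\label{confH}
\int_\Sg H^p=4^p\int_{\R^2}(\partial_3w)^p\,V^{4-3p}\,dy .
\end{equation}
If $p<\frac43$, a region where $V\to0$ contributes nothing to
\eqref{confH}. Such a region degenerates to a zero area singularity of the
kind studied in \cite{BJ}.

\begin{proof}[Proof of Theorem~\ref{sharp}(i)]
Let $\Lambda=(-\Delta)^{1/2}$ on $\R^2$, so that the Poisson extension
$\hat v$ of $v$ has $\partial_3\hat v=-\Lambda v$ on the boundary. The
function $v_*=\frac2\pi(1-|y|^2)_+^{1/2}$ satisfies $\Lambda v_*=1$ in the
unit disc \cite{Get}, and $\Lambda v_*\le0$ outside it. Since
$v_*\in W^{1,3/2}$, we have $\Lambda v_*\in L^{3/2}$. Also
\[
\int v_*=\frac43,\qquad \int v_*^4=\frac{16}{3\pi^3}.
\]
Let $v_\eta$ be $1-\eta$ times a mollification of $v_*$ at scale $\eta$.
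Then $\Lambda v_\eta\le1-\eta$. As $\eta\to0$, we have $v_\eta\to v_*$
uniformly and $\Lambda v_\eta\to\Lambda v_*$ in $L^{3/2}$. Because
$4-3p>0$, it follows that
\begin{equation}\label{small}
\int(1-\Lambda v_\eta)^p\,v_\eta^{4-3p}\longrightarrow
\int(1-\Lambda v_*)^p\,v_*^{4-3p}=0 .
\end{equation}

Fix an integer $n$, and let $v$ be a sum of $n$ translates of $v_\eta$
with disjoint supports. Then $\Lambda v\le1-\eta$ everywhere, and
$\Lambda v\le0$ off the support of $v$. In the construction above take
\[
k=1,\qquad o_1=(0,0,h),\qquad a_1=\frac{h^2}2,\qquad
V=\hat v+\frac{\tau h^2}{|x-\bar o_1|},
\]
where $h,\tau>0$. On the boundary,
\[
\partial_3G=\left(1+\frac{|y|^2}{h^2}\right)^{-3/2},\qquad
\partial_3w=(1-\tau)\,\partial_3G-\Lambda v .
\]
Thus $H>0$ if $h$ is large and $\tau$ is small. This includes the point at
infinity, because $\partial_3w$ and $V^3$ are both comparable to
$|y|^{-3}$ there.

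Let $\tau\to0$ and then $h\to\infty$. In the first limit, the integrands
in \eqref{conf} and \eqref{confH} are dominated by a multiple of
$(1+|y|)^{-4}$. Hence
\[
4\pi C\to\int v,\qquad |\Sg|\to\int v^4,\qquad
\int_\Sg H^p\to4^p\int(1-\Lambda v)^p\,v^{4-3p}.
\]
Next send the mutual distances of the translates to infinity, using
$\Lambda v_\eta=O(|y|^{-3})$, and finally let $\eta\to0$. By
\eqref{small}, the three quantities tend to $4n/3$, $16n/(3\pi^3)$ and
$0$. After rescaling to $|\Sg|=1$, the capacity is as close as we like to
$\sqrt{n\pi/48}$, and $\int_\Sg H^p$ is as small as we like. Since $n$ is
arbitrary, this proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(ii)]
We first construct examples with $k$ ends. Take $o_j=(y_j,1)$, $a_j=1$ and
$V=b\sum_j|x-\bar o_j|^{-1}$, where $0<b\le2$. Let
$\omega_j=(1+|y-y_j|^2)^{-1/2}$, so that $\int\omega_j^4=\pi$. On the
boundary,
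\[
V=b\sum_j\omega_j,\qquad \partial_3G=2\sum_j\omega_j^3,\qquad
\partial_3w=(2-b)\sum_j\omega_j^3 .
\]
Send the mutual distances of the $y_j$ to infinity. Approximating
$\omega_j$ in $L^4$ and $\omega_j^3$ in $L^{4/3}$ by compactly supported
functions, we find
\[
|\Sg|\to k\pi b^4,\qquad
\int_\Sg H^{4/3}\to k\pi\big(4(2-b)\big)^{4/3},\qquad
4\pi C\to2k\pi b .
\]
The limit of $B$ is $k\pi b^2+k\pi b(2-b)=2k\pi b$ as well. By choosing
$b$ and rescaling we can prescribe the limits $A>0$ and $I\ge0$. For $I=0$
we have $b=2$ and $H\equiv0$.

It remains to join the $k$ ends of one such manifold $M_*$ into a single
end, without changing the metric near $\Sg$ and with an arbitrarily small
change of capacity. After an inversion and a scaling, the $j$th end is
$(\{|x|\ge r_0\},w_j^4\delta)$, where $w_j$ is harmonic and
$|w_j-1|\le c/|x|\le\frac14$. We orient these charts consistently. Given a
large $r_1$, choose points $z_1,\dots,z_k\in\R^3$ far apart and put
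\[
W=1-\frac c{2r_1}+\sum_j\frac{2c}{|x-z_j|}.
\]
Then $W>w_j(\cdot-z_j)$ on $\{|x-z_j|=r_1\}$. If the $z_j$ are
sufficiently far apart, then also $W<w_j(\cdot-z_j)$ on
$\{|x-z_j|=8r_1\}$.

On $U=\R^3\setminus\bigcup_jB_{r_0}(z_j)$ define a function to be
$w_j(\cdot-z_j)$ where $|x-z_j|\le r_1$, the minimum of $w_j(\cdot-z_j)$
and $W$ where $r_1\le|x-z_j|\le8r_1$, and $W$ elsewhere. It is
superharmonic, and it is harmonic outside a compact subset of the open
annuli. Convolution with a narrow radial mollifier changes it only near
that subset, and produces a smooth superharmonic function $\tilde w$ with
$\frac12\le\tilde w\le2$. Replace the ends of $M_*$ by
$(U,\tilde w^4\delta)$. The result is a one-ended asymptotically flat
metric with $R\ge0$ on the manifold $M$ in the statement. It contains
isometrically the part of $M_*$ that extends to radius $r_1$ in each end.

Let $u_{r_1}$ be its capacitary potential. By Theorem~\ref{main}, the
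energies of the $u_{r_1}$ are bounded. Functions on $U$ extend to the $k$
well separated balls with comparable Dirichlet energy, so the Sobolev
inequality bounds $\|1-u_{r_1}\|_{L^6(U)}$ independently of $r_1$. As
$r_1\to\infty$, a subsequence converges smoothly on compact subsets of
$M_*$, including $\Sg$. The limit is harmonic, vanishes on $\Sg$, and
differs from $1$ by an $L^6$ function on each end. It therefore equals
$G/w$. So the fluxes through $\Sg$, and with them the capacities,
converge. A diagonal sequence proves (ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMO} V. Agostiniani, L. Mazzieri and F. Oronzio,
\emph{A Green's function proof of the positive mass theorem},
Comm. Math. Phys. \textbf{405} (2024).

\bibitem{Br} H. Bray,
\emph{Proof of the Riemannian Penrose inequality using the positive mass
theorem}, J. Differential Geom. \textbf{59} (2001), 177--267.

\bibitem{BJ} H. Bray and J. Jauregui,
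\emph{A geometric theory of zero area singularities in general
relativity}, arXiv:0909.0522.

\bibitem{BM} H. Bray and P. Miao,
\emph{On the capacity of surfaces in manifolds with nonnegative scalar
curvature}, Invent. Math. \textbf{172} (2008), 459--475.

\bibitem{CF} J. Chen and H. Fu,
\emph{Monotone quantities on $3$-manifolds with nonnegative scalar
curvature}, arXiv:2606.08086.

\bibitem{FS} A. Freire and F. Schwartz,
\emph{Mass-capacity inequalities for conformally flat manifolds with
boundary}, Comm. Partial Differential Equations \textbf{39} (2014).

\bibitem{Ge} C. Gerhardt,
\emph{Non-scale-invariant inverse curvature flows in Euclidean space},
Calc. Var. Partial Differential Equations \textbf{49} (2014).

\bibitem{Get} R. K. Getoor,
\emph{First passage times for symmetric stable processes in space},
Trans. Amer. Math. Soc. \textbf{101} (1961), 75--90.

\bibitem{GT} D. Gilbarg and N. Trudinger,
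\emph{Elliptic Partial Differential Equations of Second Order},
2nd ed., Springer, 1983.

\bibitem{HMT} S. Hirsch, P. Miao and L.-F. Tam,
\emph{Monotone quantities of $p$-harmonic functions and their
applications}, arXiv:2211.06939.

\bibitem{HI} G. Huisken and T. Ilmanen,
\emph{The inverse mean curvature flow and the Riemannian Penrose
inequality}, J. Differential Geom. \textbf{59} (2001), 353--437.

\bibitem{Ja} J. Jauregui,
\emph{Maximum capacity of Bartnik data and a generalization of static
metrics}, arXiv:2602.12383.

\bibitem{LLX} H. Li, R. Li and C. Xiong,
\emph{Sharp upper bounds for the capacity in the hyperbolic and Euclidean
spaces}, arXiv:2306.09009.

\bibitem{LL} J. Li and X. Li,
\emph{Minkowski inequality for surfaces}, arXiv:2612.06212.

\bibitem{MMT} C. Mantoulidis, P. Miao and L.-F. Tam,
\emph{Capacity, quasi-local mass, and singular fill-ins},
arXiv:1805.05493.

\bibitem{Miao1} P. Miao,
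\emph{Mass, capacitary functions, and the mass-to-capacity ratio},
arXiv:2207.03467.

\bibitem{Miao2} P. Miao,
\emph{Implications of some mass-capacity inequalities}, arXiv:2307.06428.

\bibitem{Or} F. Oronzio,
\emph{ADM mass, area and capacity in asymptotically flat $3$-manifolds
with nonnegative scalar curvature}, arXiv:2208.06688.

\bibitem{PS} G. P\'olya and G. Szeg\H{o},
\emph{Isoperimetric Inequalities in Mathematical Physics},
Princeton University Press, 1951.

\bibitem{Ro} N. Robbins,
\emph{Zero area singularities in general relativity and inverse mean
curvature flow}, Classical Quantum Gravity \textbf{27} (2010).

\bibitem{Sc} F. Schulze,
\emph{Nonlinear evolution by mean curvature and isoperimetric
inequalities}, arXiv:math/0606675.

\bibitem{St} D. Stern,
\emph{Scalar curvature and harmonic maps to $S^1$},
J. Differential Geom. \textbf{122} (2022).

\bibitem{XYZ} C. Xia, J. Yin and X. Zhou,
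\emph{New monotonicity for $p$-capacitary functions in $3$-manifolds with
nonnegative scalar curvature}, Adv. Math. \textbf{440} (2024).

\bibitem{Xi} C. Xiong,
\emph{Sharp bounds for the first two eigenvalues of an exterior Steklov
eigenvalue problem}, arXiv:2304.11297.

\end{thebibliography}

\end{document}
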